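\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Path}{\mathbb P}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\co}{\colon\thinspace}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
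\newcommand{\wt}{\widetilde}
\newcommand{\hG}{\widehat G}
\newcommand{\cX}{\check X}
\newcommand{\cW}{\check W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title{Drilling hyperbolic groups in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a hyperbolic group with boundary $S^n$, and let $H$ be a quasi-convex subgroup whose domain of discontinuity has universal cover $\R^n$, for instance one whose limit set is an unknotted $(n-2)$--sphere. We show that $H$ can be drilled out of $G$ if its cosets are far enough apart. The result is a relatively hyperbolic pair whose Bowditch boundary is a cell-like image of $S^n$, and is homeomorphic to $S^n$ when $n\neq 3,4$. The case $n=2$, $H\cong\Z$ is the drilling theorem of Groves, Ha\"issinsky, Manning, Osajda, Sisto and Walsh. The same argument gives a group-theoretic form of the Gromov--Thurston branching construction.
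\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Negative curvature survives surgery in codimension two. If a totally geodesic submanifold of codimension two is removed from a closed hyperbolic manifold, the complement has relatively hyperbolic fundamental group and the Bowditch boundary is again a sphere. This is a theorem of Belegradek \cite{BelR}; see \cite{BelC,BelHru} for relative hyperbolicity in other geometries. Branching over the submanifold instead of removing it gives the manifolds of Gromov and Thurston \cite{GT}. All of these constructions start from a Riemannian metric.

Groves, Ha\"issinsky, Manning, Osajda, Sisto and Walsh \cite[Theorem B]{Drill} showed that in the lowest dimension no manifold is needed. If a hyperbolic group has boundary $S^2$, and the translates of the axis of some element are far apart, then that axis can be drilled out, and the drilled group has Bowditch boundary $S^2$. Their motivation was the Cannon Conjecture, a proof of which has since been announced \cite{OAI}. Granting that proof, which we do not use, groups with boundary $S^2$ are covered by classical hyperbolic geometry. No such uniformization exists for boundary $S^n$ with $n\geq 3$, as the examples of \cite{GT} show. So the higher-dimensional case, mentioned and left aside in \cite[Remark 1.9]{Drill}, is where a coarse theory of drilling is really needed. It is the subject of this paper.

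The following extends \cite[Definition 1.3]{Drill}, where $H$ is cyclic.

\begin{definition}
A \emph{drilling} of a hyperbolic group $G$ along a subgroup $H$ consists of a relatively hyperbolic pair $(\hG,P)$, a subgroup $N\unlhd P$, and an isomorphism $\hG/\ncl{N}\cong G$ which induces an isomorphism $P/N\cong H$.
\end{definition}

\begin{definition}
A \emph{quasi-convex triple} $(X,H,Y)$ consists of a locally finite hyperbolic simplicial graph $X$, an infinite group $H<\Aut(X)$ acting properly, and a nonempty quasi-convex set of vertices $Y$ which is a finite union of $H$--orbits. We write $\Lambda$ for the limit set of $Y$, and we require $\Omega=\partial X\ssm\Lambda$ to be nonempty and connected.

A group $G$ with $H<G<\Aut(X)$ is \emph{$\Sigma$--separating} if it acts properly and cocompactly on $X$, and $d(Y,gY)\geq\Sigma$ for all $g\in G\ssm H$.
\end{definition}

Let $\wt\Omega\to\Omega$ be a connected regular cover, with deck group $N$, to which every element of $H$ lifts. The pairs consisting of an element of $H$ and a lift of its action on $\Omega$ form the \emph{group of lifts} $P$. It fits in an exact sequence
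\[ 1\to N\to P\to H\to 1 .\]
Here is our main result.

\begin{thmA}\label{t:main}
Let $n\geq2$, and let $(X,H,Y)$ be a quasi-convex triple such that $\partial X\cong S^n$ and the universal cover $\wt\Omega$ of $\Omega$ is homeomorphic to $\R^n$. There is $\Sigma>0$ such that every $\Sigma$--separating group $G$ has a drilling $(\hG,P)$ along $H$ with the following properties.
\begin{enumerate}
\item $N=\pi_1\Omega$, and $P$ is the group of lifts of $H$ to $\wt\Omega$.
\item\label{i:sphere} If $n\neq3,4$, the Bowditch boundary of $(\hG,P)$ is homeomorphic to $S^n$.
\item\label{i:ce} For every $n$, this boundary is the image of $S^n$ under a cell-like map. It is an ANR homology $n$--manifold, it is homotopy equivalent to $S^n$, and its product with $\R^2$ is homeomorphic to $S^n\times\R^2$.
\item If $H$ is torsion-free, then $\hG$ has torsion exactly when $G$ does.
\end{enumerate}
\end{thmA}

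For $n=3,4$ we do not know whether the boundary in \eqref{i:ce} is always a manifold.

\begin{example}
If $(\partial X,\Lambda)$ is homeomorphic to the standard pair $(S^n,S^{n-2})$, then $\Omega\cong S^1\times\R^{n-1}$. The theorem applies, and $N$ is infinite cyclic, generated by a \emph{meridian} $\mathfrak m$. When $n=2$ and $H=\langle g\rangle$, the group $P$ is the fundamental group of $\Omega/\langle g\rangle$. This surface is a torus if $g$ preserves orientation and a Klein bottle otherwise, so we recover \cite[Theorem B]{Drill}.
\end{example}

\begin{example}
For $n=2$ the condition on $\wt\Omega$ is automatic. So $H$ may also be a free group of higher rank, in which case $P$ is a closed hyperbolic surface group. This is the coarse version of drilling out a graph.
\end{example}

\begin{remark}
If the Bowditch boundary is $S^n$, then $P$ acts properly and cocompactly on $\R^n$. Hence for $n\geq3$ no drilling with $H$ and $N$ both cyclic can have boundary $S^n$, and passing to larger subgroups is unavoidable.
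\end{remark}

We also obtain a counterpart of the Gromov--Thurston construction. The fundamental groups of their manifolds are virtually quotients of drilled groups by a power of the meridian; see \cite{SV}.

\begin{thmA}\label{t:branch}
Suppose in Theorem~\ref{t:main} that $(\partial X,\Lambda)\cong(S^n,S^{n-2})$, and fix $k\geq2$. Then $\Sigma$ and the drillings can be chosen so that $G_k=\hG/\ncl{\mathfrak m^k}$ is hyperbolic, $P/\langle\mathfrak m^k\rangle$ embeds in $G_k$, and the Gromov boundary of $G_k$ satisfies \eqref{i:sphere} and \eqref{i:ce}. In particular $\partial G_k\cong S^n$ if $n\neq3,4$.
\end{thmA}

The construction of the drilled group does not need the boundary to be a sphere.

\begin{thmA}\label{t:general}
Let $(X,H,Y)$ be any quasi-convex triple. Let $\wt\Omega\to\Omega$ be a connected regular cover to which every element of $H$ lifts, with deck group $N$ and group of lifts $P$. There is $\Sigma>0$ such that every $\Sigma$--separating group $G$ has a drilling $(\hG,P)$ along $H$ with these $P$ and $N$. Each finite subgroup of $\hG$ is conjugate into $P$ or injects into $G$. Each finite subgroup of $G$ is conjugate into $H$ or lifts isomorphically to $\hG$.
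\end{thmA}

The next two consequences extend \cite[Corollaries C and D]{Drill}, and are deduced in the same way.

\begin{corA}
Let $G$ be hyperbolic with $\partial G\cong S^n$, $n\geq 2$. Let $H$ be a separable quasi-convex subgroup such that $\partial G\ssm\Lambda H$ is connected with universal cover $\R^n$. Then some finite index subgroup containing $H$ has a drilling along $H$ as in Theorem~\ref{t:main}.
\end{corA}
\begin{proof}
Let $X$ be a Cayley graph of $G$, let $Y=H$, and take $\Sigma$ from Theorem~\ref{t:main}. Choose a finite index subgroup which contains $H$ and no other element of length less than $\Sigma$. It is $\Sigma$--separating.
\end{proof}

\begin{corA}
If $G$ is torsion-free in Theorem~\ref{t:main}, then $(\hG,P)$ is a $\mathrm{PD}(n+1)$--pair. This includes the cases $n=3,4$.
\end{corA}
\begin{proof}
The group $\hG$ is torsion-free, and $P$ is the fundamental group of the closed aspherical manifold $\Omega/H$. So $P$ has a finite classifying space, and by \cite{Dah} so does $\hG$. By \cite[Theorem 1.3]{MW}, such a relatively hyperbolic pair is $\mathrm{PD}(n+1)$ if its boundary is a homology $n$--manifold with the integral \v Cech cohomology of $S^n$. Now apply Theorem~\ref{t:main}\eqref{i:ce}.
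\end{proof}

Section~\ref{s:outline} describes the proof and its sources, and Section~\ref{s:background} lists the results we quote. Sections~\ref{s:tubes}--\ref{s:family} construct the drilled group and prove Theorem~\ref{t:general}. In Section~\ref{s:map} we map a sphere to its boundary, and in Section~\ref{s:cell} we study that map. The proofs of Theorems~\ref{t:main} and~\ref{t:branch} are assembled in Section~\ref{s:proof}. An index of notation follows.

\section{Outline of the proof of Theorem~\ref{t:main}}\label{s:outline}

The group is built on the plan of \cite{Drill}: remove tubes around the translates of $Y$, pass to a cover, attach horoballs, and apply the coarse Cartan--Hadamard theorem. Unwrapping one tube gives a model space $M$, whose boundary is the one-point compactification of $\wt\Omega$. Unwrapping all of them gives a space $W$, in which large balls are isometric to balls in $X$ or in $M$. The hyperbolicity constant of $W$ does not depend on $\Sigma$.

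The identification of $\partial W$ is different. In \cite{Drill}, which builds on \cite{GMS}, it is exhibited as a limit of $2$--spheres and then recognized by a planarity criterion, which is special to dimension two. We construct a cell-like map $F\co S^n\to\partial W$.

Each vertex $v$ of $W$ has its own sphere at infinity, namely $\partial X$ or $\partial M$. We attach to each edge a homeomorphism between the spheres of its ends. When the model changes, this is a local section of $\wt\Omega\to\Omega$ on the part of the sphere which looks large from $v$, extended arbitrarily by the Schoenflies theorem. We have no control on the extensions. However, they can be arranged so that going around a short loop disturbs only those directions which point back toward a base vertex. Composing along geodesics from the base vertex, each point $\xi\in S^n$ then determines a coherent field of directions on $W$. Following this field leads to a point $F(\xi)\in\partial W$.

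Seen from any vertex, $F$ is bi-Lipschitz up to an additive error which tends to $0$ as $\Sigma\to\infty$ (Proposition~\ref{p:F}). It follows that the fibers of $F$ are cellular, and that general position in $S^n$ passes to $\partial W$. Theorems of Moore and Edwards finish the proof.

Several ingredients have precedents. Boundary points are described by locally coherent data in \cite{CP}, following Gromov. Mann and Manning \cite{MM} build semi-conjugacies onto boundary spheres by a shadowing argument. Cell-like maps are used to recognize boundaries in \cite{DJ}. Our induction over colors in Section~\ref{s:cell} is in the spirit of \cite{BL}.

\section{Background}\label{s:background}

\subsection{Hyperbolic graphs}
A set of vertices is identified with the full subgraph it spans. Graphs other than $X$ may have loops and multiple edges. A connected graph is \emph{$\ell$--simply connected} if its fundamental group is normally generated by loops of length at most $\ell$.

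Let $\Upsilon$ be a locally finite hyperbolic graph. We choose an integer $\delta\geq1$ so that all geodesic triangles, including ideal ones, are $\delta$--slim, and so that Gromov products on $\Upsilon\cup\partial\Upsilon$ satisfy
\begin{equation}\label{e:four}
(a|c)_v\geq\min\{(a|b)_v,(b|c)_v\}-\delta .
\end{equation}
Let $Q$ be a $\lambda$--quasi-convex set of vertices, with limit set $\Lambda Q$, and put $d_Q=d(\cdot,Q)$. A path is \emph{descending} if $d_Q$ drops by one along each edge. We use the following standard consequences of slimness and tree approximation; see \cite[III.H]{BH} and \cite{GdlH}. The integer $c_0\geq1$ and the implied constants depend only on $\delta$ and $\lambda$.
\begin{enumerate}[(H1)]
\item Each set $\{d_Q\leq t\}$ is $O(1)$--quasi-convex. Suppose $d_Q(x)\geq t$. A geodesic from $x$ to a point of this set is $O(1)$--close to any descending path from $x$ for its first $d_Q(x)-t$ steps. Afterwards it stays $O(1)$--close to the set.
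\item If $t\geq0$ and $d_Q\geq t+c_0$ along a geodesic $[x,y]$, then descending paths from $x$ and $y$ cross the level $d_Q=t$ at most $c_0$ apart.
\item Along a ray ending in $\Lambda Q$, the function $d_Q$ is eventually $O(1)$. Along any other ray it tends to infinity. In $\partial\Upsilon\ssm\Lambda Q$, we have $\xi_j\to\xi$ if and only if the distance from $Q$ to the geodesics $(\xi_j,\xi)$ tends to infinity.
\item A $c_0$--local geodesic, finite or not, is a quasi-geodesic. It is at Hausdorff distance $O(1)$ from any geodesic with the same ends. The same holds for a concatenation of geodesics of length at least $c_0$ whose Gromov products at the corners are at most $\delta$.
\item The graph $\Upsilon$ and all balls in it are $O(1)$--simply connected.
\end{enumerate}

\subsection{Relative hyperbolicity}
The \emph{combinatorial horoball} on a connected graph $S$ has vertices $(x,j)$, where $x$ is a vertex of $S$ and $j\geq0$ is the \emph{depth}. Depth zero is a copy of $S$. The vertex $(x,j)$ is joined to $(x,j+1)$, and for $j\geq1$ it is joined to each $(y,j)$ with $0<d_S(x,y)\leq2^j$. This graph is hyperbolic and has one boundary point \cite[Section 3]{GM}.

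We use Gromov's definition of relative hyperbolicity. Suppose that $\hG$ acts properly on a proper hyperbolic space, permutes transitively a family of disjoint open horoballs, and is cocompact on their complement. If $P$ is the stabilizer of one horoball, then $(\hG,P)$ is relatively hyperbolic, and the boundary of the space is its Bowditch boundary \cite{BowRH}.

\subsection{Two criteria for hyperbolicity}

\begin{proposition}[{\cite[Proposition 3.1]{BowCC}}]\label{p:guess}
Suppose that any two vertices $x,y$ of a graph lie in a chosen connected subgraph $\Path(x,y)$. Suppose there is $c$ such that $\Path(x,y)$ always lies in the $c$--neighborhood of $\Path(x,z)\cup\Path(z,y)$, and has diameter at most $c$ when $d(x,y)\leq1$. Then the graph is hyperbolic, and each $\Path(x,y)$ is at uniformly bounded Hausdorff distance from the geodesics $[x,y]$.
\end{proposition}

\begin{theorem}[{\cite[Theorem A.1]{Cou}}]\label{t:CH}
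Let $r\geq10^7\nu>0$. Suppose a graph is $10^{-5}r$--simply connected, and each of its balls of radius $r$ satisfies \eqref{e:four} with constant $\nu$. Then the graph satisfies \eqref{e:four} with constant $300\nu$.
\end{theorem}

\subsection{Cell-like maps}
A nonempty compact subset of $S^n$ is \emph{cellular} if each of its neighborhoods contains a closed $n$--cell having the set in its interior. A surjection with cellular fibers is cell-like. A compact metric space has the \emph{disjoint disks property} if any two maps of the disk $B^2$ into it can be uniformly approximated by maps with disjoint images.

\begin{theorem}\label{t:CE}
Let $n\geq2$, and let $F\co S^n\to Z$ be a continuous surjection with cellular fibers onto a finite-dimensional metric space.
\begin{enumerate}
\item $Z$ is an ANR homology $n$--manifold, $F$ is a homotopy equivalence, and $Z\times\R^2\cong S^n\times\R^2$.
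\item Every map $B^2\to Z$ is a uniform limit of maps $F\circ\alpha$ with $\alpha\co B^2\to S^n$.
\item \textup{(Moore)} If $n=2$, then $Z\cong S^2$.
\item \textup{(Edwards \cite{Edw})} If $n\geq5$ and $Z$ has the disjoint disks property, then $Z\cong S^n$.
\end{enumerate}
\end{theorem}
Proofs can be found in \cite[Sections 16, 17 and 24--26]{Dav}.

\section{Covers of tube complements}\label{s:tubes}

Fix a quasi-convex triple $(X,H,Y)$ and a cover $p\co\wt\Omega\to\Omega$ as in Theorem~\ref{t:general}. In this section we transfer the cover from $\Omega$ to the complement of a tube around $Y$. We may assume that $\Aut(X)$ is cocompact, since otherwise there is no group $G$ to consider.

\begin{convention}\label{c:uniform}
A constant is \emph{uniform} if it depends only on these data and on the choices made in Sections~\ref{s:tubes} and~\ref{s:model}. In particular it does not depend on $\Sigma$ or $G$. From now on $O(1)$ denotes a quantity bounded by a uniform constant.
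\end{convention}

The \emph{height} of a vertex is $h(x)=d(x,Y)$. For $a,b\in X^{(0)}\cup\Omega$, let $\mu(a,b)$ be the least height of a vertex on any geodesic from $a$ to $b$, with $\mu(\xi,\xi)=\infty$ for $\xi\in\Omega$. Put $\mu(a,b)=0$ if $a$ or $b$ lies in $\Lambda$. The function $\mu$ is $H$--invariant, and slimness gives
\begin{equation}\label{e:mu}
\mu(a,c)\geq\min\{\mu(a,b),\mu(b,c)\}-\delta .
\end{equation}
Two boundary points with large $\mu$ are close in any fixed visual metric, since the geodesics joining them are far from a fixed vertex of $Y$.

The group $H$ acts properly discontinuously and cocompactly on $\Omega$ \cite{Swe}. Hence $P$ does so on $\wt\Omega$. As $\wt\Omega$ is connected and locally compact, $P$ is finitely generated.

\begin{lemma}\label{l:parallel}
There are a uniform integer $t_1>0$, a $P$--set $E\supset\wt\Omega$, and an equivariant extension
\[ p\co E\to\Omega\cup\{x\in X^{(0)}: h(x)\geq t_1\} \]
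whose fibers are free $N$--orbits. There is also a $P$--invariant, reflexive, symmetric relation $\parallel$ on $E$, read ``is parallel to'', with the following properties.
\begin{enumerate}
\item If $\tilde a\parallel\tilde b$, then $\mu(p\tilde a,p\tilde b)\geq t_1$. If $\mu(p\tilde a,b)\geq t_1$, then exactly one point over $b$ is parallel to $\tilde a$.
\item If $\tilde a\parallel\tilde b$, $\tilde b\parallel\tilde c$ and $\mu(p\tilde a,p\tilde c)\geq t_1$, then $\tilde a\parallel\tilde c$.
\item Each point of $\Omega$ has an open neighborhood carrying a continuous section $\psi$ of $p$ such that $\psi(\xi)\parallel\psi(\eta)$ whenever $\mu(\xi,\eta)\geq t_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varrho_0$ be a metric on the one-point compactification of $\wt\Omega$, and put $\varrho(\zeta,\zeta')=\sup_{g\in P}\varrho_0(g\zeta,g\zeta')$. The translates of a compact set have $\varrho_0$--diameters tending to zero, so the invariant metric $\varrho$ induces the topology of $\wt\Omega$. By cocompactness, there is $\kappa>0$ such that distinct points of a fiber are at least $10\kappa$ apart. Again by cocompactness, there is an integer $t_0>0$ such that, whenever $\mu(p\zeta,\eta)\geq t_0$, some point over $\eta$ is within $\kappa$ of $\zeta$. Therefore
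\begin{equation}\label{e:dich}
\mu(p\zeta,p\zeta')\geq t_0\quad\Longrightarrow\quad\varrho(\zeta,\zeta')\leq\kappa\ \text{ or }\ \varrho(\zeta,\zeta')\geq9\kappa .
\end{equation}

Every vertex $x$ is $O(1)$--close to a bi-infinite geodesic. By (H1), one half of that geodesic stays above height $h(x)-O(1)$. So for some uniform integer $a_0$, the shadow
\[ \Sh(x)=\{\xi\in\partial X:\mu(x,\xi)\geq h(x)-a_0\} \]
is always nonempty. Put $\Sh(\xi)=\{\xi\}$ for $\xi\in\Omega$, and let $t_1=t_0+a_0+2\delta$. If $\mu(a,b)\geq t_1$, then by \eqref{e:mu} any two points of $\Sh(a)\cup\Sh(b)$ have $\mu\geq t_0$.

Let $a$ be a point of $\Omega$ or a vertex of height at least $t_1$. By \eqref{e:dich}, being within $\kappa$ is an equivalence relation on $p^{-1}(\Sh(a))$. Its classes, which we call sheets, map bijectively to $\Sh(a)$ and form a free $N$--orbit. Let $E$ be the set of pairs consisting of such a point $a$ and a sheet over $\Sh(a)$. Two pairs, over $a$ and $b$, are parallel if $\mu(a,b)\geq t_1$ and the union of their sheets has diameter at most $\kappa$. Items (1) and (2) follow from \eqref{e:dich}. For (3), take a local section whose image has diameter at most $\kappa$.
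\end{proof}

Combining (1), (3) and (H3), we can describe the topology of $\wt\Omega$:
\begin{equation}\label{e:conv}
\zeta_j\to\zeta\quad\Longleftrightarrow\quad\mu(p\zeta_j,p\zeta)\to\infty\ \text{ and eventually }\ \zeta_j\parallel\zeta .
\end{equation}

Set $R=t_1+3\delta$, and let $C=\{h\geq R\}\subset X$ be the \emph{tube complement}. Let $\wt C$ be the graph whose vertices are the points of $E$ over $C$, two of them being adjacent if they are parallel and have adjacent images. The group $P$ acts properly on $\wt C$, and $p\co\wt C\to C$ is a covering with group $N$. Neither graph need be connected.

\begin{lemma}\label{l:trivial}
Suppose that any two vertices of a subgraph of $C$ have $\mu\geq t_1$. Then its preimage is a disjoint union of copies of it, each consisting of mutually parallel vertices. This applies to balls of $X$ contained in $C$, and to geodesic polygons with at most four sides contained in $C$.
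\end{lemma}
\begin{proof}
By Lemma~\ref{l:parallel}, parallelism is an equivalence relation on the preimage, and each class is a section. By \eqref{e:mu}, any two vertices of a ball or polygon as in the statement have $\mu\geq R-3\delta$.
\end{proof}

\section{Unwrapping one tube}\label{s:model}

\subsection{The model space}

\begin{construction}\label{con:model}
The finitely generated group $P$ has finitely many orbits of vertices of height $R$ in $\wt C$. Add finitely many free $P$--orbits of \emph{new edges} between these vertices, so that they span a connected graph $\wt S$. We define the \emph{core} $A_0$ in one of two ways.
\begin{itemize}
\item In the \emph{cusped case}, $A_0$ is the combinatorial horoball on $\wt S$.
\item In the \emph{branched case}, which requires $N$ to be finite, $A_0=\wt S$.
\end{itemize}
The \emph{model} is the connected, locally finite graph $M=\wt C\cup A_0$.
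\end{construction}

The branched case is used only for Theorem~\ref{t:branch}. There $\wt S$ is quasi-isometric to $P$, and hence to $H$. So in both cases $A_0$ is hyperbolic in its own metric. Since $P$ is cocompact on $\wt S$, the $\wt S$--distance between two of its vertices is bounded in terms of their distance in $M$.

Define the height on $M$ by $h=R+d(\cdot,A_0)$. On $\wt C$ this is the height pulled back from $X$. Applying Lemma~\ref{l:trivial} to a ball of radius $2r$ shows that
\begin{equation}\label{e:local}
p\co B(x,r)\to B(px,r)\ \text{ is an isometry whenever } h(x)>R+2r .
\end{equation}

\begin{proposition}\label{p:model}
The graph $M$ is hyperbolic, and $A_0$ is quasi-isometrically embedded in it. The subgraphs $\{h\leq t\}$ with $t\geq R$ are $O(1)$--simply connected, independently of $t$.
\end{proposition}
\begin{proof}
For each vertex $x$, fix a descending path to $A_0$ and write $x_t$ for its vertex of height $t$. Let $c_0$ be the constant of (H2) for $Y\subset X$, and put $c=3c_0$. We claim that, whichever descending paths are used,
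\begin{equation}\label{e:merge}
d(x,y)\leq r\quad\Longrightarrow\quad d(x_t,y_t)\leq c\ \text{ for } R\leq t\leq h(x)-r-2c_0 .
\end{equation}
We may assume $h(x)\geq R+r+2c_0$. The ball $B(px,r)$ lies in $C$, so a geodesic $[px,py]$ lifts to a path from $x$ to $y$. For $R+c_0\leq t\leq h(x)-r-c_0$, (H2) gives $d(px_t,py_t)\leq c_0$. The quadrilateral with corners $px,py,py_t,px_t$ lies in $C$, so it lifts, and $d(x_t,y_t)\leq c_0$. Descending the last $c_0$ levels adds at most $2c_0$. This proves \eqref{e:merge}.

Let $m=m(x,y)$ be the largest integer in $[R,\min\{h(x),h(y)\}]$ such that $d(x_t,y_t)\leq c$ for all $R<t\leq m$. Let $\Path(x,y)$ consist of the two descending paths down to height $m$, together with a \emph{bridge} from $x_m$ to $y_m$. The bridge is a geodesic of $M$ if $m>R$, and a geodesic of $A_0$ if $m=R$. By \eqref{e:merge}, the path $\Path(x,y)$ has length $O(1)$ when $d(x,y)\leq1$.

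Given a third vertex $z$, put $m'=\min\{m(x,z),m(z,y)\}$. Then $m(x,y)\geq m'-2c-2c_0$. This is trivial if $m'=R$, and otherwise follows from \eqref{e:merge} applied to $x_{m'}$ and $y_{m'}$. Consider $x_t$ with $t\geq m'$. If $t\geq m(x,z)$, it lies on $\Path(x,z)$. If not, then $t\geq m(z,y)$, and $x_t$ is within $c+2$ of $z_t\in\Path(z,y)$. The same reasoning applies to $y_t$. So both descending parts of $\Path(x,y)$ are $O(1)$--close to $\Path(x,z)\cup\Path(z,y)$, and so is the bridge if $m(x,y)>R$.

If $m(x,y)=R$, the bridge is $O(1)$--close to the union of $A_0$--geodesics $[x_R,z_R]$ and $[z_R,y_R]$. If $m(x,z)=R$, we take the first of these to be the bridge of $\Path(x,z)$. Otherwise it has length $O(1)$, so it is close to $x_R$, which has been dealt with. The second is treated likewise. By Proposition~\ref{p:guess}, $M$ is hyperbolic and $A_0$ is quasi-convex. Distances in $A_0$ are bounded in terms of distances in $M$, so $A_0$ is quasi-isometrically embedded.

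Finally, let $xy$ be an edge of $\{h\leq t\}$ which is not in $A_0$. Join $x_R$ to $y_R$ by a path of length $O(1)$ in $\wt S$. Join $x_u$ to $y_u$ by a geodesic for each $R<u\leq h(x)-1-2c_0-c$. By \eqref{e:merge}, these paths lie in $\{h\leq t\}$ and cut the strip between the two descending paths into loops of length $O(1)$. So every loop in $\{h\leq t\}$ can be pushed into $A_0$ across short loops, and (H5) applies to $A_0$.
\end{proof}

\subsection{The boundary of the model}

\begin{lemma}\label{l:geod}
There are a uniform $R_1$ and a $P$--equivariant homeomorphism identifying $\wt\Omega$ with $\partial M\ssm\Lambda A_0$, such that the following hold for $a,b\in M^{(0)}\cup\partial M$.
\begin{enumerate}
\item Suppose $a\parallel b$ and $\mu(pa,pb)\geq R_1$. Then the lift, parallel to $a$, of a geodesic from $pa$ to $pb$ is at Hausdorff distance $O(1)$ from each geodesic from $a$ to $b$.
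\item Suppose a geodesic from $a$ to $b$ has height at least $t\geq R_1$ throughout. Then $a,b\in E$, $a\parallel b$, and $\mu(pa,pb)\geq t-O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{e:local}, lifts and projections of geodesics of large height are local geodesics at a large scale, so (H4) applies to them. In particular, take a geodesic of $M$ of height at least $t\geq R_1$. Any two vertices of its projection have $\mu\geq t-O(1)\geq t_1$, so its own vertices are mutually parallel by Lemma~\ref{l:trivial}. This proves (1) and (2) when $a$ and $b$ are vertices.

Given $\zeta\in\wt\Omega$, take a ray of large height ending at $p\zeta$, and lift it parallel to $\zeta$. The lift converges to a point of $\partial M\ssm\Lambda A_0$. Conversely, a ray of $M$ ending outside $\Lambda A_0$ has a tail of large height. The projection of this tail converges to some $\xi\in\Omega$, and all vertices of the tail are parallel to the same point over $\xi$. Neither construction depends on the ray. Indeed, asymptotic rays are eventually $O(1)$--close, and two vertices of large height are close exactly when they are parallel and have close images.

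The two constructions are equivariant and mutually inverse, and with this identification (1) and (2) hold for ideal endpoints as well. By (1) and (2), the criterion for convergence given by (H3) in $M$ is equivalent to \eqref{e:conv}. So the identification is a homeomorphism.
\end{proof}

\begin{corollary}\label{c:modelsphere}
We have $\partial M\cong S^n$ in the cusped case if $\wt\Omega\cong\R^n$. The same is true in the branched case if $(\partial X,\Lambda)\cong(S^n,S^{n-2})$.
\end{corollary}
\begin{proof}
In the cusped case $\Lambda A_0$ is a point, so $\partial M$ is the one-point compactification of $\wt\Omega$.

In the branched case $p$ embeds $\wt S$ quasi-isometrically in $X$ and identifies $\Lambda A_0$ with $\Lambda$. We claim that the resulting map $p\co\partial M\to\partial X$ is continuous. Suppose that points $\zeta_j\in\wt\Omega$ converge to $\lambda\in\Lambda A_0$, and fix a vertex $x\in\wt S$. Choose $g_j\in P$ so that the points $g_j^{-1}\zeta_j$ lie in a compact subset of $\wt\Omega$. The $g_j$ leave every finite set. The products $(g_j^{-1}x|g_j^{-1}\zeta_j)_x$ are bounded, so the rays $[x,\zeta_j)$ pass within bounded distance of $g_jx$. For the same reason the rays $[px,p\zeta_j)$ pass within bounded distance of $p(g_jx)$. Hence $g_jx\to\lambda$ and $p\zeta_j\to p\lambda$, proving the claim.

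The finite cyclic cover $\wt\Omega\to\Omega$ extends to a branched cover $S^n\to\partial X$. Consider the natural bijection $S^n\to\partial M$ over $\partial X$. It is continuous on $\wt\Omega$. It is continuous elsewhere because $\partial M$ is compact and $p$ is continuous and one-to-one over $\Lambda$. So it is a homeomorphism.
\end{proof}

\section{Unwrapping a family of tubes}\label{s:family}

Fix a uniform $\ell_0$ such that $X$, its balls, and the subgraphs $\{h\leq t\}$ of $M$ are $\ell_0$--simply connected. Let $\sigma$ be a multiple of $1000$. In the rest of the paper, $\sigma$ is assumed to exceed finitely many uniform constants, which are specified by the arguments as they occur. Put $\Sigma=100\sigma$, and let $G$ be $\Sigma$--separating.

\subsection{Construction of the drilled space}
The stabilizer of $Y$ in $G$ is $H$, so the translates $Y_i$ of $Y$ are indexed by $i\in G/H$. We write $h_i$, $\mu_i$, $C_i$ and $\wt C_i$ for the corresponding translates of $h$, $\mu$, $C$ and $\wt C$.

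Start with the graph $\bigcap_iC_i$. Attach to it the new edges of $\wt S/N$ and their $G$--translates, one copy for each $i$. Call the result $\cX$. It is connected, because a path in $X$ which enters a tube can be diverted along the corresponding copy of $\wt S/N$. The group $G$ acts on $\cX$ properly and cocompactly.

The \emph{collars} $L_i=\{R\leq h_i\leq10\sigma\}\subset\cX$ are connected and pairwise disjoint. Each has a connected regular cover $\wt L_i$ with group $N$, a copy of $\{h\leq10\sigma\}\subset\wt C\cup\wt S$.

\begin{construction}\label{con:W}
Let $\cN\unlhd\pi_1\cX$ be normally generated by
\begin{enumerate}[(a)]
\item the loops in a collar $L_i$ which lift to loops in $\wt L_i$, and
\item the loops of length at most $\ell_0$ which are not contained in a collar.
\end{enumerate}
Let $p\co\cW\to\cX$ be the corresponding cover. Let $\hG$ be the group of pairs consisting of an element of $G$ and a lift of it to $\cW$.
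\end{construction}

The families (a) and (b) are $G$--invariant. So $\hG\to G$ is onto with kernel $\pi_1\cX/\cN$, and $\hG$ acts properly and cocompactly on $\cW$.

\begin{lemma}\label{l:collars}
Each component of $p^{-1}(L_i)$ is isomorphic to $\wt L_i$ as a cover of $L_i$. The stabilizer in $\hG$ of a component over the collar of $Y$ is $P$. The kernel of $\hG\to G$ is $\ncl N$.
\end{lemma}
\begin{proof}
By (a), each component is a quotient of $\wt L_i$. To show that it is $\wt L_i$, it suffices to extend $\wt L_i$ to a cover of $\cX$ in which all lifts of the loops (a) and (b) are closed. Over the edges of $X$, use $\wt C_i$. For $j\neq i$, any two vertices of $L_j$ have $\mu_i\geq80\sigma$, by (H1). So we may lift the new edges of $L_j$ by joining parallel vertices, and the cover is then trivial over $L_j$. A loop of type (b) has $h_j>10\sigma-\ell_0$ for every $j$. It therefore lies in a ball of $X$ contained in $C_i$, and Lemma~\ref{l:trivial} applies.

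For $g\in H$, each lift of $g$ to a component over the collar of $Y$ extends uniquely to a lift of $g$ to $\cW$. The lifts to that component are exactly the elements of $P$ over $g$. This proves the second assertion.

Collapse each collar of $\cX$ to a point, and each connected subgraph $\{h_i\leq10\sigma\}$ of $X$ to a point. The two quotient graphs are the same. Since $X$ is $\ell_0$--simply connected, the fundamental group of this quotient is normally generated by the loops (b). Hence $\pi_1\cX/\cN$ is normally generated by the images of the groups $\pi_1L_i$. These images are conjugates of $N$ in $\hG$.
\end{proof}

Each lifted collar contains one copy of $\wt S$. Attach a copy of $A_0$ along it, and call the resulting graph $W$. In the branched case $W=\cW$. The copies of $A_0$ are the \emph{cores} of $W$. The group $\hG$ acts properly on $W$ and permutes the cores transitively.

For a core $A$, put $h_A=R+d(\cdot,A)$. The subgraph $\{h_A\leq10\sigma\}$ of $W$ is identified with the subgraph $\{h\leq10\sigma\}$ of a copy $M_A$ of $M$, compatibly with the projections to $X$. These subgraphs are pairwise disjoint. When we work near a core lying over $Y_i$, heights in $X$ and the symbols $\mu$ and $\parallel$ refer to $Y_i$.

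\begin{definition}\label{d:near}
A vertex $v$ is \emph{near} $A$ if $h_A(v)\leq\sigma$, and then we put $M_v=M_A$. It is \emph{far} if it is near no core, and then we put $M_v=X$.
\end{definition}

\begin{proposition}\label{p:W}
For each vertex $v$, the ball $B(v,\sigma/4)$ is carried isometrically onto a ball of $M_v$, by the identification above if $v$ is near a core, and by $p$ if $v$ is far. The graph $W$ is $O(1)$--hyperbolic and its cores are $O(1)$--quasi-convex. Geodesics of $W$ and of $M_A$ joining the same two points of $\{h_A\leq2\sigma\}$ are at Hausdorff distance $O(1)$.
\end{proposition}
\begin{proof}
If $h_A(v)\leq3\sigma$, then $B(v,\sigma/2)\subset\{h_A\leq10\sigma\}$, so $B(v,\sigma/4)$ is isometric to the corresponding ball of $M_A$. If $v$ is far, the ball $B(pv,\sigma/2)$ of $X$ lies in $\cX$ and meets no new edge. Its loops of length at most $\ell_0$ belong to $\cN$, by (a), (b) and Lemma~\ref{l:trivial}. So it lifts isomorphically, and the first assertion follows.

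The group $\pi_1W$ is normally generated by lifts of the loops (b) and by loops in the subgraphs $\{h_A\leq10\sigma\}$. Hence $W$ is $\ell_0$--simply connected. Theorem~\ref{t:CH} now bounds its hyperbolicity constant in terms of those of $X$ and $M$. A geodesic of $M_A$ between points of $\{h_A\leq2\sigma\}$ stays in $\{h_A\leq3\sigma\}$, so it is a local geodesic of $W$ at scale $\sigma/4$. The remaining assertions follow from (H4).
\end{proof}

From now on $\delta$ is a uniform constant which serves for $X$, $M$ and $W$.

\subsection{Proof of Theorem~\ref{t:general}}
Use the cusped case. Consider the function equal to $d(\cdot,A)$ outside a core $A$ and to minus the depth inside it. It is $1$--Lipschitz, and any two vertical rays of $A$ eventually have adjacent vertices at each depth. So it is within $1$ of the horofunction of a vertical ray starting at depth zero. Thus the sets $A\ssm\cW$ are disjoint open horoballs with cocompact complement. The pair $(\hG,P)$ is therefore relatively hyperbolic, with Bowditch boundary $\partial W$. By Lemma~\ref{l:collars}, it is a drilling of $G$ along $H$.

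For finite subgroups we argue as in \cite[Section 10]{Drill}. A finite group $\Gamma<\hG$ has an orbit $\Gamma v$ of diameter $O(1)$. If $v$ is near $A$, then $\Gamma$ stabilizes $A$. If $v$ is far, then $p$ is injective on $\Gamma v$. Deck transformations act freely, so in this case $\Gamma$ injects into $G$.

Similarly, a finite group $\Gamma<G$ has an orbit $\Gamma x\subset X$ of diameter $O(1)$. If $h_i(x)\leq\sigma$ for some $i$, then $\Gamma$ stabilizes $Y_i$. Otherwise the $\sigma/8$--neighborhood of $\Gamma x$ is a connected $\Gamma$--invariant graph which lifts isomorphically to $\cW$. The lifts of elements of $\Gamma$ which preserve one such copy form a subgroup mapping isomorphically onto $\Gamma$. \qed

\section{A map from the sphere to the boundary}\label{s:map}

\begin{assumption}\label{a:spheres}
In Sections~\ref{s:map} and~\ref{s:cell}, both $\partial X$ and $\partial M$ are homeomorphic to $S^n$, where $n\geq2$. We allow the cusped and the branched case.
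\end{assumption}

Fix a far vertex $o\in W$, and put $s=\sigma/10$. For a vertex $v$ and $\xi\in\partial M_v$, choose a ray in $M_v$ from $v$ to $\xi$. Let $q_v(\xi)$ be its vertex at distance $s$ from $v$, regarded as a vertex of $W$ by Proposition~\ref{p:W}. Another choice of ray moves $q_v(\xi)$ by $O(1)$.

\subsection{Transition maps}

\begin{lemma}\label{l:extend}
Let $w\in M$ be a vertex of height $\sigma$. There is a homeomorphism $e_w\co\partial X\to\partial M$ which sends each $\xi$ with $\mu(pw,\xi)\geq\sigma/5$ to the point over $\xi$ parallel to $w$.
\end{lemma}
\begin{proof}
Take a compact set in $\Omega$ meeting every $H$--orbit. Cover it by the interiors of finitely many closed $n$--cells with bicollared boundary, each inside a neighborhood as in Lemma~\ref{l:parallel}(3). These choices do not depend on $\sigma$.

The set $U=\{\xi:\mu(pw,\xi)\geq\sigma/5\}$ contains $\Sh(pw)$, so it is nonempty. After translating by an element of $P$, we may assume that it meets the compact set. Any two of its points have $\mu\geq\sigma/5-\delta$. So for large $\sigma$ it lies in one of the cells, say $B$. Choose the section $\psi$ near $B$ to be parallel to $w$ at one point of $U$. By Lemma~\ref{l:parallel}(2), it is parallel to $w$ on all of $U$.

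Both $B\subset\partial X$ and $\psi(B)\subset\partial M$ have bicollared boundary. By the generalized Schoenflies theorem \cite{Bro}, the closures of their complements are $n$--cells. Extend $\psi|_B$ over these cells by coning.
\end{proof}

The \emph{rim} of a core $A$ is the set of vertices with $h_A=\sigma$. Let $o_A$ be a rim vertex closest to $o$. Call a rim vertex $w$ \emph{exposed} if $h_A\geq\sigma/2$ along some geodesic $[o,w]$. Define $f_w\co\partial X\to\partial M_A$ by
\[ f_w=\begin{cases}e_{o_A}&\text{if $w$ is exposed,}\\ e_w&\text{otherwise.}\end{cases} \]
Thus all exposed vertices of one rim use the same homeomorphism. For every rim vertex $w$,
\begin{equation}\label{e:section}
\mu(pw,\xi)\geq\sigma/4\quad\Longrightarrow\quad pf_w(\xi)=\xi\ \text{ and }\ f_w(\xi)\parallel w .
\end{equation}
This needs proof only when $w$ is exposed. In that case $[o,w]$ passes $O(1)$--close to $o_A$, by (H1). So a geodesic $[o_A,w]$ of $M_A$ has height at least $\sigma/2-O(1)$. Lemma~\ref{l:geod}(2) gives $o_A\parallel w$ and $\mu(po_A,pw)\geq\sigma/2-O(1)$. Then $\mu(po_A,\xi)\geq\sigma/5$, and \eqref{e:section} follows from Lemma~\ref{l:parallel}(2).

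For adjacent vertices $v,w$ we now define a homeomorphism $T_{vw}\co\partial M_v\to\partial M_w$. If $M_v=M_w$, it is the identity. Otherwise one of the two, say $v$, is far and the other lies on a rim. We then put $T_{vw}=f_w$ and $T_{wv}=f_w^{-1}$. \emph{Transport} along an edge-path means the composition of these maps.

\begin{lemma}\label{l:direction}
If $v,w$ are adjacent and $\xi\in\partial M_v$, then $d(q_v(\xi),q_w(T_{vw}\xi))=O(1)$.
\end{lemma}
\begin{proof}
This is clear if $M_v=M_w$. By symmetry we may assume that $v$ is far and $w$ lies on the rim of $A$. It suffices to compare the rays $[pw,\xi)$ in $X$ and $[w,f_w\xi)$ in $M_A$ for their first $s$ steps. If $\mu(pw,\xi)\geq\sigma/4$, we use \eqref{e:section}, Lemma~\ref{l:geod}(1) and \eqref{e:local}.

Suppose $\mu(pw,\xi)<\sigma/4$. Then $[pw,\xi)$ comes down to height $\sigma/2$. So does the ray from $w$ to $\zeta=f_w\xi$. For otherwise Lemma~\ref{l:geod}(2) gives $\zeta\parallel w$ and $\mu(pw,p\zeta)\geq\sigma/4$. Then $f_w(p\zeta)=\zeta$ by \eqref{e:section}, although $p\zeta\neq\xi$ and $f_w$ is injective. By (H1), both rays follow descending paths for $\sigma/2>s$ steps. A descending path in $M_A$ projects to one in $X$, so we are done.
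\end{proof}

\begin{lemma}\label{l:holonomy}
Let $\ell$ be a uniform constant, and let $\sigma$ be large. Then transport around a loop of length at most $\ell$ based at $v$ fixes every $\xi\in\partial M_v$ with $(o|q_v(\xi))_v\leq s/2$.
\end{lemma}
\begin{proof}
The loop meets at most one rim, say that of $A$. The transport is an alternating product, of even length, of maps $f_w$ and $f_{w'}^{-1}$. If all rim vertices of the loop are exposed, it is the identity.

Suppose that a rim vertex $w$ of the loop is not exposed. Let $w^-$ be the vertex $s$ steps along a descending path from $w$. By (H1), the geodesic $[w,o]$ passes $O(1)$--close to $w^-$. If the ray from $v$ to $\xi$ in $M_v$ came down to height $\sigma/2$, then $q_v(\xi)$ would also be $O(1)$--close to $w^-$. This would give $(o|q_v(\xi))_v\geq s-O(1)$, contrary to hypothesis. So the ray stays above height $\sigma/2$.

Regard $v$ as a vertex of $M_A$. If $M_v=X$, let $\zeta$ be the point over $\xi$ parallel to $v$. If $M_v=M_A$, let $\zeta=\xi$ and apply Lemma~\ref{l:geod}(2). In both cases $\zeta\parallel v$ and $\mu(pv,p\zeta)\geq\sigma/2-O(1)$. Hence every rim vertex $w'$ of the loop is parallel to $\zeta$ and has $\mu(pw',p\zeta)\geq\sigma/4$. By \eqref{e:section}, each $f_{w'}$ sends $p\zeta$ to $\zeta$. So the product fixes $\xi$.
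\end{proof}

\subsection{Coherent fields of directions}
Choose a spanning tree of $W$ in which the paths issuing from $o$ are geodesics of $W$. By local finiteness, every point of $\partial W$ is the end of a ray from $o$ in this tree. Let
\[ \Phi_v\co\partial X=\partial M_o\to\partial M_v \]
be transport along the tree from $o$ to $v$.

\begin{lemma}\label{l:coherent}
If $v,w$ are adjacent and $\xi\in\partial X$, then $(q_v(\Phi_v\xi)|q_w(\Phi_w\xi))_v\geq s/5$.
\end{lemma}
\begin{proof}
Let $U=\{\eta\in\partial M_v:(o|q_v(\eta))_v\leq s/4\}$ and $\Psi=T_{wv}\Phi_w\Phi_v^{-1}$. We first show that $\Psi$ fixes each $\eta\in U$. For $u$ on the tree path from $o$ to $v$, put $\eta_u=\Phi_u\Phi_v^{-1}\eta$ and $b(u)=(o|q_u(\eta_u))_u$.

Suppose that $b(u)\leq s/4$ and that $u'$ precedes $u$ by $j\leq2\delta$ steps. Write $q=q_u(\eta_u)$ and $q'=q_{u'}(\eta_{u'})$. Then
\[ (o|q)_{u'}=b(u)-j+(q|u)_{u'} .\]
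Since $(o|u)_{u'}=0$, one of $(o|q)_{u'}$ and $(q|u)_{u'}$ is at most $\delta$. So $(o|q)_{u'}\leq\max\{b(u)-j,0\}+\delta$. By Lemma~\ref{l:direction} we have $(q|q')_{u'}\geq s-O(1)$, and \eqref{e:four} gives
\[ b(u')\leq\max\{b(u)-j,0\}+2\delta .\]
Working back from $v$ in blocks of $2\delta$ steps, we get $b(u)\leq s/4+2\delta\leq s/2$ along the whole path.

The tree paths to $v$ and $w$ are geodesics with adjacent ends. Join corresponding vertices by rungs of length $O(1)$, the first rung being trivial and the last being the edge $vw$. Consecutive rungs bound a loop of length $O(1)$ based at a vertex $u$ of the first path. By Lemma~\ref{l:holonomy}, transport around it fixes $\eta_u$. By induction, transport across a rung from $u$ to a vertex $u''$ of the second path sends $\eta_u$ to $\Phi_{u''}\eta_o$. For the last rung, this says that $\Psi\eta=\eta$.

As $\Psi$ is a bijection, it also preserves the complement of $U$. So for any $\eta\in\partial M_v$, either $\Psi\eta=\eta$, or both $q_v(\eta)$ and $q_v(\Psi\eta)$ have product greater than $s/4$ with $o$ at $v$. In both cases $(q_v(\eta)|q_v(\Psi\eta))_v\geq s/4-\delta$. Take $\eta=\Phi_v\xi$. By Lemma~\ref{l:direction}, $q_v(\Psi\eta)$ is $O(1)$--close to $q_w(\Phi_w\xi)$.
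\end{proof}

Put $\sigma_0=\sigma/1000$.

\begin{lemma}\label{l:field}
Suppose that each vertex $v$ of $W$ is assigned a vertex $q_v$ with $d(v,q_v)=s$, and that $(q_v|q_w)_v\geq s/5$ whenever $v,w$ are adjacent. Then there is $z\in\partial W$ such that $(q_v|z)_v\geq\sigma_0$ for every $v$.
\end{lemma}
\begin{proof}
Let $r=s/25=4\sigma_0$. Moving the base point to $u$ and iterating \eqref{e:four} along a geodesic, we obtain
\begin{equation}\label{e:chain}
d(u,v)\leq r\quad\Longrightarrow\quad(q_u|q_v)_u\geq5r-r-\delta\lceil\log_2r\rceil\geq3r .
\end{equation}
Put $v_0=o$, and let $v_{j+1}$ be the vertex at distance $r$ from $v_j$ on a geodesic $[v_j,q_{v_j}]$. With products based at $v_{j+1}$, we have $(v_j|q_{v_j})=0$ and, by \eqref{e:chain}, $(q_{v_j}|v_{j+2})\geq r-\delta$. Hence $(v_j|v_{j+2})\leq\delta$. By (H4), the $v_j$ lie $O(1)$--close to a ray ending at some $z\in\partial W$, and $(q_{v_j}|z)_{v_j}\geq r-O(1)$.

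Let $v$ be any vertex. A ray $[v,z)$ passes $O(1)$--close to $v_j$ for large $j$. By \eqref{e:chain}, it therefore contains a vertex $u$ with $(q_u|z)_u\geq r/2$. Let $u$ be any such vertex, and let $u'$ precede it on the ray by $i\leq r$ steps. Since $(u'|z)_u=O(1)$, we have $(u'|q_u)_u=O(1)$. So $(q_u|z)_{u'}\geq r/2+i-O(1)$, and \eqref{e:chain} gives
\[ (q_{u'}|z)_{u'}\geq r/2+i-O(1) .\]
For $i=r$ this is again at least $r/2$, so we can work back toward $v$ in blocks of $r$ steps. After a last, shorter block we obtain $(q_v|z)_v\geq r/2-O(1)\geq\sigma_0$.
\end{proof}

Write $Z=\partial W$. By Lemmas~\ref{l:coherent} and~\ref{l:field}, there is a function $F\co\partial X\to Z$ such that
\begin{equation}\label{e:F}
(q_v(\Phi_v\xi)|F\xi)_v\geq\sigma_0\qquad\text{for all } v \text{ and } \xi .
\end{equation}

Fix a small uniform $\varepsilon>0$. Let $\rho_v$ be the visual metric on $Z$ obtained from $e^{-\varepsilon(\cdot|\cdot)_v}$ by the usual chain construction \cite[III.H.3.21]{BH}. The two agree up to a uniform factor. For far $v$, let $\rho'_v$ be the analogous metric on $\partial X$, based at $pv$. Since $\Aut(X)$ is cocompact, the spaces $(\partial X,\rho'_v)$ fall into a finite list of isometry types which does not depend on $\sigma$ or $G$.

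\begin{proposition}\label{p:F}
The map $F$ is continuous. There is a uniform $K\geq1$ such that, with $\theta=Ke^{-\varepsilon\sigma_0}$, every far vertex $v$ and all $\xi,\eta\in\partial X$ satisfy
\begin{align*}
\rho_v(F\xi,F\eta)&\leq K\rho'_v(\Phi_v\xi,\Phi_v\eta)+\theta ,\\
\rho'_v(\Phi_v\xi,\Phi_v\eta)&\leq K\rho_v(F\xi,F\eta)+\theta .
\end{align*}
\end{proposition}
\begin{proof}
For every vertex $v$, far or not,
\begin{equation}\label{e:products}
\min\{(F\xi|F\eta)_v,\sigma_0\}=\min\{(\Phi_v\xi|\Phi_v\eta)_v,\sigma_0\}+O(1),
\end{equation}
where the second product is taken in $M_v$. Indeed, both sides are within $O(1)$ of $\min\{(q_v(\Phi_v\xi)|q_v(\Phi_v\eta))_v,\sigma_0\}$. For the left side this follows from \eqref{e:F}, and for the right side from the definition of $q_v$. Exponentiating gives the two inequalities.

Suppose that $\xi_j\to\xi$ and $F\xi_j\to z\neq F\xi$. Choose $v$ on a geodesic from $z$ to $F\xi$. For large $j$ and $\eta=\xi_j$, the left side of \eqref{e:products} is $O(1)$ and the right side is $\sigma_0+O(1)$. This is impossible for large $\sigma$. As $Z$ is compact, $F$ is continuous.
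\end{proof}

Note that $K$ is fixed, while $\theta$ tends to $0$ as $\sigma\to\infty$.

\section{Cellularity and disjoint disks}\label{s:cell}

Let $O_v\subset Z$ be the set of ends of tree rays from $o$ which pass through $v$. Let $O_v^+$ be its open $r_0$--neighborhood in the metric $\rho_v$. By \eqref{e:four}, we can choose the uniform constant $r_0>0$ so small that all rays from $o$ to points of $O_v^+$ pass $O(1)$--close to $v$. It follows that the $\rho_o$--diameter of $O_v^+$ tends to $0$ as $d(o,v)\to\infty$. Moreover, if $v_j\to z$, then the sets $O_{v_j}^+$ eventually lie in any neighborhood of $z$.

\subsection{The fibers}

\begin{proposition}\label{p:cellular}
The map $F$ is onto and has cellular fibers. If $z$ lies in the limit set of a core, then $F^{-1}(z)$ is a single point.
\end{proposition}
\begin{proof}
Let $z\in Z$, and let $\gamma$ be a tree ray ending at $z$. For $z'\neq z$, we have $(z|z')_v=O(1)$ for all $v$ sufficiently far along $\gamma$.

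Suppose $z\in\Lambda A$. By (H3), a tail of $\gamma$ is near $A$, so along it $\Phi_v$ is a single map $\Phi$. This tail is a local geodesic of $M_A$ and converges to some $\zeta\in\partial M_A$. For $v$ on the tail, $(q_v(\zeta)|z)_v\geq s-O(1)$. Put $\xi=\Phi^{-1}\zeta$. By \eqref{e:F}, we have $(F\xi|z)_v\geq\sigma_0-O(1)$ along the whole tail, so $F\xi=z$. If $\eta\neq\xi$, then $(\Phi\eta|\zeta)_v=O(1)$ sufficiently far along the tail, and \eqref{e:products} shows that $F\eta\neq z$.

Suppose that $z$ lies in no $\Lambda A$. Then $\gamma$ contains infinitely many far vertices $v$. For each of them, $\partial X$ has two points with product $O(1)$ at $pv$. By \eqref{e:products}, the image of $F$ has two points with product $O(1)$ at $v$. One of these, say $z_v$, satisfies $(o|z_v)_v=O(1)$. So $z_v\to z$ as $v\to z$. The image of $F$ is closed, and hence contains $z$.

For such $v$, the set $\Phi_v(F^{-1}(z))$ has $\rho'_v$--diameter at most $\theta$. Apply the Lebesgue number lemma to each of the finitely many isometry types of $(\partial X,\rho_v')$. For large $\sigma$, it shows that this set lies in the interior of a closed $n$--cell $B_v$ of diameter at most $r_0/2K$. By Proposition~\ref{p:F}, and because $\theta<r_0/2$, the cell $\Phi_v^{-1}(B_v)$ lies in $F^{-1}(O_v^+)$. As $v\to z$, these cells eventually lie in any given neighborhood of $F^{-1}(z)$.
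\end{proof}

\subsection{Colored covers}
The estimates of Proposition~\ref{p:F} concern far vertices only. The next lemma provides enough of them.

\begin{lemma}\label{l:cover}
There are uniform constants $J,K_1\geq1$ with the following property. For each $\epsilon>0$ there are a finite union $Z_0$ of limit sets of cores, and a set $\cV$ of far vertices colored by $1,\dots,J$, such that:
\begin{enumerate}
\item The sets $O_v$ with $v\in\cV$ cover $Z\ssm Z_0$. The sets $O_v^+$ miss $Z_0$ and have $\rho_o$--diameter less than $\epsilon$.
\item Each neighborhood of $Z_0$ contains $O_v^+$ for all but finitely many $v\in\cV$.
\item If $v,v'\in\cV$ are distinct and $O_v^+$ meets $O_{v'}^+$, then $v$ and $v'$ have different colors and $\rho_v\leq K_1\rho_{v'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r$ be a large integer. Consider the finitely many cores $A$ such that some vertex of $B(o,r+\sigma)$ is near $A$. Let $Q$ be the union of $B(o,r)$ and the sets $\{h_A\leq2\sigma\}$ for these cores. Each of these sets is $O(1)$--quasi-convex and meets the ball, so $Q$ is $O(1)$--quasi-convex. Put $Z_0=\Lambda Q$ and $\cV=\{v:d_Q(v)=\sigma\}$.

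Every $v\in\cV$ is far. If $v\in B(o,r+\sigma)$, this is because the vertices of that ball which are near a core lie in $Q$. Otherwise $h_A(v)=3\sigma$ for some $A$.

By (H3), a tree ray ending outside $Z_0$ passes through $\cV$. A ray from $o$ ending in $Z_0$ stays $O(1)$--close to $Q$, so its end lies in no $O_v^+$ with $v\in\cV$. Since $d(o,\cV)\geq r$, item (1) holds for large $r$. Item (2) holds because $\cV$ accumulates only on $Z_0$.

If $O_v^+$ meets $O_{v'}^+$, some ray from $o$ passes through vertices $x,x'$ which are $O(1)$--close to $v,v'$. Say $x$ comes first. Both have $d_Q=\sigma+O(1)$, so (H1), applied to the geodesic from $x'$ back to $o\in Q$, gives $d(x,x')=O(1)$. Thus $d(v,v')=O(1)$, which gives $K_1$. Balls of radius $O(1)$ about far vertices are isometric to balls of $X$, so they contain $O(1)$ vertices. A greedy coloring therefore uses a uniform number of colors.
\end{proof}

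\begin{corollary}\label{c:dim}
The space $Z$ is finite-dimensional.
\end{corollary}
\begin{proof}
By Proposition~\ref{p:cellular}, the compact set $Z_0$ embeds in $S^n$. So it is covered, with multiplicity at most $n+1$, by open subsets of $Z$ of diameter less than $\epsilon$. Adding the sets $O_v^+$ gives an open cover of $Z$ of multiplicity at most $n+1+J$, by sets of diameter less than $\epsilon$.
\end{proof}

\subsection{General position}

\begin{lemma}\label{l:gp}
Let $n\geq5$. For each $a>0$ there is $\omega(a)>0$, independent of $\sigma$ and $G$, with the following property. For every far $v$, any two maps $B^2\to(\partial X,\rho'_v)$ can be deformed, by homotopies moving points at most $a$, to maps whose images are at least $\omega(a)$ apart.
\end{lemma}
\begin{proof}
There are finitely many isometry types to consider. For each, fix a sufficiently fine PL triangulation of the sphere. Push the first map into the $2$--skeleton, and the second into the $2$--skeleton of the dual cell decomposition. These two compact sets are disjoint because $n\geq5$.
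\end{proof}

\begin{proposition}\label{p:DDP}
If $n\geq5$ and $\sigma$ is large, then $Z$ has the disjoint disks property.
\end{proposition}
\begin{proof}
We begin with the constants. Given $a_1,\dots,a_J>0$, put
\[ \Delta_j=K_1\sum_{i=j+1}^J(Ka_i+\theta),\qquad0\leq j\leq J .\]
We require
\begin{equation}\label{e:constants}
(1+K_1)\Delta_0<r_0/3\qquad\text{and}\qquad2K\Delta_j+\theta<\omega(a_j)\quad(1\leq j\leq J).
\end{equation}
Choose $a_1,a_2,\dots,a_J$ in turn, decreasing so quickly that \eqref{e:constants} holds with $0$ in place of $\theta$. These choices are uniform, so \eqref{e:constants} holds once $\sigma$ is large.

By Theorem~\ref{t:CE}(2), it suffices to separate maps of the form $F\alpha_0$ and $F\beta_0$, where $\alpha_0,\beta_0\co B^2\to\partial X$. By general position we may assume that $\alpha_0$ and $\beta_0$ have disjoint images. Given $\epsilon>0$, take $Z_0$ and $\cV$ from Lemma~\ref{l:cover}, and discard those $v$ for which $O_v$ is empty. Below, $\gamma$ stands for either $\alpha$ or $\beta$. For $v\in\cV$, choose a continuous function $\chi_v^\gamma\co B^2\to[0,1]$ which equals $1$ where $\rho_v(F\gamma_0(x),O_v)\leq r_0/3$ and vanishes where this distance is at least $2r_0/3$. Functions $\chi_v^\gamma$ of the same color have disjoint supports.

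For $j=1,\dots,J$, define $\alpha_j$ and $\beta_j$ as follows. For each $v$ of color $j$, apply Lemma~\ref{l:gp}, with $a=a_j$, to $\Phi_v\alpha_{j-1}$ and $\Phi_v\beta_{j-1}$. Compose the two homotopies with $\Phi_v^{-1}$. At a point $x$, run the homotopy of $\gamma_{j-1}$ up to time $\chi_v^\gamma(x)$. Doing this for all $v$ of color $j$ gives $\gamma_j$.

Suppose $F\gamma_0(x)\in O_v^+$. A change at $x$ in step $i$ comes from a vertex $v'$ with $F\gamma_0(x)\in O_{v'}^+$. By Proposition~\ref{p:F}, it moves the image in $Z$ by at most $Ka_i+\theta$ in the metric $\rho_{v'}$. Lemma~\ref{l:cover}(3) then gives
\begin{equation}\label{e:move}
\rho_v(F\gamma_j(x),F\gamma_i(x))\leq\Delta_j\qquad(0\leq j\leq i\leq J).
\end{equation}
In particular, if $F\gamma_0(x)\in O_v$, then $F\gamma_i(x)\in O_v^+$ for all $i$. If $F\gamma_0(x)\in Z_0$, nothing changes at $x$. So $F\gamma_i$ is $\epsilon$--close to $F\gamma_0$.

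To continue the induction, we must check at each step that $\gamma_j$ is continuous. If $F\gamma_0(x)\notin Z_0$, then $x$ has a neighborhood meeting only finitely many supports, by Lemma~\ref{l:cover}(2). Suppose $F\gamma_0(x)\in Z_0$. Each $O_v$ is at positive distance from $Z_0$, and only finitely many $O_v^+$ have diameter above any given positive bound. So $F\gamma_j$ is continuous at $x$. The fiber of $F$ over $F\gamma_0(x)$ is a point, so $\gamma_j$ is continuous at $x$ too.

We claim that $F\alpha_J$ and $F\beta_J$ have disjoint images. Suppose $F\alpha_J(x)=F\beta_J(y)=z$. If $z\in Z_0$, then nothing changed at $x$ or $y$. Proposition~\ref{p:cellular} gives $\alpha_0(x)=\beta_0(y)$, which is false. Otherwise $F\alpha_0(x)\in O_v$ and $F\beta_0(y)\in O_{v'}$ for some $v,v'\in\cV$, and $z\in O_v^+\cap O_{v'}^+$. By \eqref{e:move} and \eqref{e:constants},
\[ \rho_v(F\beta_0(y),O_v)\leq\rho_v(F\beta_0(y),z)+\rho_v(z,F\alpha_0(x))\leq(K_1+1)\Delta_0<r_0/3 .\]
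So $\chi_v^\alpha(x)=\chi_v^\beta(y)=1$. Let $j$ be the color of $v$. Using Proposition~\ref{p:F} and \eqref{e:move} once more,
\begin{align*}
\omega(a_j)&\leq\rho'_v(\Phi_v\alpha_j(x),\Phi_v\beta_j(y))\\
&\leq K\rho_v(F\alpha_j(x),F\beta_j(y))+\theta\ \leq\ 2K\Delta_j+\theta .
\end{align*}
This contradicts \eqref{e:constants}.
\end{proof}

\section{Proofs of Theorems~\ref{t:main} and~\ref{t:branch}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply the cusped construction to the universal cover of $\Omega$, with $\sigma$ large enough for Sections~\ref{s:family}--\ref{s:cell}. By the proof of Theorem~\ref{t:general}, we obtain a drilling which satisfies (1) and has Bowditch boundary $Z=\partial W$.

Assumption~\ref{a:spheres} holds by Corollary~\ref{c:modelsphere}. By Propositions~\ref{p:F} and~\ref{p:cellular} and Corollary~\ref{c:dim}, the map $F\co\partial X\to Z$ satisfies the hypotheses of Theorem~\ref{t:CE}. This gives (3), and also (2) for $n=2$. For $n\geq5$, item (2) follows from Proposition~\ref{p:DDP} and Theorem~\ref{t:CE}(4).

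Finally, $N$ is torsion-free, being the fundamental group of an aspherical manifold. If $H$ is torsion-free, then so is $P$, and (4) follows from the statement about finite subgroups in Theorem~\ref{t:general}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:branch}]
The subgroup $N_k=\langle\mathfrak m^k\rangle$ is normal in $P$. The cover $\wt\Omega/N_k$ of $\Omega$ has deck group $\Z/k$ and group of lifts $P/N_k$. The conclusions of Lemma~\ref{l:parallel} pass to $E/N_k$, if two orbits are called parallel when they contain parallel points. So we can run the branched construction for this cover, using $\wt C/N_k$ and $\wt S/N_k$. Choose $\ell_0$, and then $\sigma$, large enough both for this construction and for the cusped one above.

The two constructions have the same graph $\cX$ and the same loops of type (b). The additional loops of type (a) in the branched construction are the loops in collars whose monodromy in $\wt L_i$ lies in $N_k$. Hence the branched space is $\cW/\ncl{\mathfrak m^k}$, and its group is $G_k=\hG/\ncl{\mathfrak m^k}$. This group contains $P/N_k$, by Lemma~\ref{l:collars}. It acts properly and cocompactly on the branched space, which is hyperbolic by Proposition~\ref{p:W}. Assumption~\ref{a:spheres} holds by Corollary~\ref{c:modelsphere}, so the boundary is identified as in the previous proof.
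\end{proof}

\section{Notation index}

\begin{itemize}
\item $h$ is height, and $\mu(a,b)$ is the least height on a geodesic from $a$ to $b$ (Section~\ref{s:tubes}). The relation $\parallel$ is from Lemma~\ref{l:parallel}.
\item $p$ denotes every projection to $X$, $\cX$ or $\partial X$.
\item $M$ is the model and $A_0$ is its core (Construction~\ref{con:model}).
\item $W$ is the drilled space, $A$ is a core of $W$, and $Z=\partial W$. The local model $M_v$ is from Definition~\ref{d:near}.
\item $q_v$, $T_{vw}$, $\Phi_v$ and $F$ are defined in Section~\ref{s:map}.
\item $\delta$, $R$, $R_1$, $\ell_0$, $K$, $K_1$, $J$ and $r_0$ are uniform (Convention~\ref{c:uniform}). The constant $\sigma$ is chosen after all of them. It determines $\Sigma=100\sigma$, $s=\sigma/10$, $\sigma_0=\sigma/1000$ and the error $\theta$.
\end{itemize}

\end{document}
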